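# Uniqueness of the tangent cone at infinity for Allen–Cahn solutions in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract**: *We prove that every bounded entire solution of the Allen–Cahn equation in $\mathbb R^3$ with quadratic energy growth has a unique tangent cone at infinity, and that its energy ratio converges at a logarithmic rate. Nothing is assumed about stability, index or symmetry, and the cone may have arbitrary singularities and multiplicities. Some steps of the proof adapt the slicing and hole-filling that Bellettini used for pseudo holomorphic cycles.*

*Primary Subject*: 35J61

*Secondary Subjects*: 49Q20, 35B40

## 1 Introduction

Seen from far away, an entire solution of an elliptic equation often resembles a simpler geometric object, and attempts at classification usually begin by identifying this object. For the Allen–Cahn equation
$$\Delta u=W'(u),\qquad W(u)=\tfrac14(1-u^2)^2, \tag{1}$$
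the object is a minimal cone. It is found by a *blow down analysis*, which we recall for a bounded solution on $\mathbb R^3$.

Let $\sigma=\int_{-1}^1\sqrt{2W}$ and $e=\frac12|\nabla u|^2+W(u)$. The rescaled energy measures and the *energy ratio* are
$$\mu_R=\sigma^{-1}R\,e(Rx)\,dx,\qquad \Theta(R)=\frac1{\sigma\pi R^2}\int_{B_R}e .$$
The function $\Theta$ is nondecreasing [17]. If it is bounded, the $\mu_R$ have weak limits along sequences $R\to\infty$, called *tangent cones at infinity*. Each limit is the weight of a stationary integral varifold ([13], Theorem 1) and is invariant under dilations. By [2] its link is a *geodesic net*: finitely many arcs of great circles, with positive integer multiplicities, balanced at the vertices.

The question is whether different sequences can give different cones. They cannot if $\Theta$ converges fast enough, namely if
$$\int_1^\infty\big(\Theta(2R)-\Theta(R)\big)^{1/2}\,\frac{dR}R<\infty. \tag{2}$$
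Let us review the cases in which uniqueness is known.

In [21] K. Wang proves uniqueness for solutions in the plane with linear energy growth. There the link is a finite set. In [20] he treats, in every dimension, solutions whose density at infinity is close to one.

In $\mathbb R^3$, the argument of L. Ambrosio and X. Cabré [3] shows that stable solutions with quadratic growth are one-dimensional, and solutions of finite index are studied in [11]. General solutions are more complicated. The planar saddle solution, extended to $\mathbb R^3$, has a singular link, and the solutions of [10] have tangent cones of higher multiplicity.

In [18] L. Simon proves uniqueness for minimal submanifolds by a Łojasiewicz inequality, when one tangent cone has multiplicity one and a smooth link. Without these hypotheses the submanifold cannot be written as a graph over the cone. For minimal surfaces with quadratic area growth, the counterpart of our question was raised by W. Meeks (see [14], and [12], [5] for special cases).

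In [4] C. Bellettini obtains a rate of decay for pseudo holomorphic 2-cycles of any multiplicity, with no graphical description. A blow up in the sense of algebraic geometry turns the defect in the monotonicity formula into the energy of the angular variable. On a good slice, the oscillation of this variable on a connected component is bounded by the measure of its range, which gives a Poincaré inequality without parametrizing anything. Hole-filling then gives the decay.

We use slicing, this oscillation bound and hole-filling in parts of our argument for (1). The interface has no complex structure, and its cone may be singular along rays, so we work in cylindrical coordinates about a line. The Poincaré inequality is Lemma 2.2 and the main hole-filling argument is Lemma 3.1. We apply them about many lines and at all scales. The outcome is that a good slice of the interface is an almost balanced net with a bounded number of edges, up to errors almost linear in the square root of the defect. A finite-dimensional Łojasiewicz inequality, used as in [18], completes the proof.

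Other ingredients also have precedents. Lemma 2.1 combines the slicing of [13] with the proof of Allard's strong constancy lemma [1]. Height bounds for varifolds are in [15] and [8], and non-concentration of energy by induction on the multiplicity appears in [16]. Lemma 3.7 is a covering by density drops in the manner of [9]. Splitting into clusters is the classical way of counting collisions of particles [19]. H. Bosch [7] bounds the number of vertices of an exactly stationary net near a multiple line, and Lemma 3.6 is an approximate, two-dimensional relative of his result.

**Setting and main statement.** Throughout, $u$ is a bounded solution of (1) on $\mathbb R^3$ with $\Theta(R)\le\Lambda$ for all $R$.

**Theorem 1.1.** *The tangent cone of $u$ at infinity is unique: as $R\to\infty$, $\mu_R$ converges weakly to the area measure of the cone over a geodesic net $\Gamma\subset S^2$. On each component of $S^2\setminus\Gamma$, the functions $u(R\,\cdot)$ converge locally uniformly to $1$ or to $-1$. The integral in (2) is bounded in terms of $\Lambda$ alone, and*
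$$\Theta(\infty)-\Theta(R)=O\big((\log R)^{-1-\gamma}\big)$$
*for some $\gamma=\gamma(\Lambda)>0$.*

We deduce this from the following inequality.

**Theorem 1.2.** *There are a finite set $\Sigma$ and constants $C$ and $\gamma\in(0,1)$, depending only on $\Lambda$, such that for all $R\ge1$*
$$\operatorname{dist}(\Theta(R),\Sigma)\le C\Big(\Theta(16R)-\Theta(R/16)+R^{-1/10}\Big)^{\frac{1+\gamma}2}. \tag{3}$$

## 2 Preliminaries.

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $\Lambda$ and on parameters already fixed. "Boundedly many" is meant in the same sense. Nonnegative functions are identified with the measures they define, and $\hat x=x/|x|$.

We may assume that $u$ is not constant, so $|u|<1$. Modica's inequality [17] states that $|\nabla u|^2\le2W(u)$. It gives $|\nabla\sqrt{W(u)}|\lesssim\sqrt{W(u)}$, and interior estimates for $\partial_iu$ then give $|\nabla^2u|\lesssim\sqrt{W(u)}$. By comparison, $1-|u|$ decays exponentially with the distance from $\{|u|\le9/10\}$.

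Replace $u$ by $u(\cdot/\kappa)$ and put
$$\mu=\frac1\sigma\Big(\frac\kappa2|\nabla u|^2+\frac{W(u)}\kappa\Big),\quad v=\sqrt{\kappa/\sigma}\,\nabla u,\quad \xi=\mu-|v|^2,\quad S=\mu\,\mathrm{Id}-v\otimes v. \tag{4}$$
Then $\xi\ge0$, $0\le S\le\mu\,\mathrm{Id}$, $\operatorname{tr}S=2\mu+\xi$ and $\operatorname{div}S=0$. If $\nu$ is the radial direction from $x_0$, it follows that
$$\frac d{d\rho}\frac{\mu(B_\rho(x_0))}{\rho^2}=\frac1{\rho^2}\int_{\partial B_\rho(x_0)}(v\cdot\nu)^2+\frac{\xi(B_\rho(x_0))}{\rho^3}. \tag{5}$$
In particular $\mu(B_\rho(x_0))\le\pi\Lambda\rho^2$. Also $\mu(B_\rho(x_0))\gtrsim\rho^2$ if $|u(x_0)|\le9/10$ and $\rho\ge\kappa$.

**Choice of a good slice.** Fix $R$ and call $\varepsilon^2$ the quantity in parentheses in (3). It suffices to prove (3) for small $\varepsilon$. Let $\beta=(v\cdot x)^2+\xi$. For $\kappa=1/R$, (5) gives $\beta(B_8\setminus B_{1/8})+\xi(B_8)\lesssim\varepsilon^2$.

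The weak type estimate for the maximal function provides a radius in $[1,2]$ at which the maximal function of the radial distribution of $\beta$ on this shell is $\lesssim\varepsilon^2$. We change $\kappa$ so that this radius becomes $1$. Then $\kappa\le\varepsilon^{20}$ and
$$\beta(\{||x|-1|<w\})\lesssim\varepsilon^2w\qquad(0<w\le\tfrac12), \tag{6}$$
$$\rho^{-1}\int_{\partial B_\rho}S(\hat x,\hat x)=2\pi\Theta(R)+O(\varepsilon^2)\qquad(\tfrac12\le\rho\le2). \tag{7}$$
From now on we work in $\{\frac12<|x|<2\}$. Errors are measured by
$$b(Y)=|\log\varepsilon|\,\beta(Y)^{1/2}+\varepsilon^2,\qquad h(r)=\varepsilon|\log\varepsilon|\,r^{1/4},\qquad n(r)=h(r)/r .$$
Let $r_*=(\varepsilon|\log\varepsilon|)^{4/3}$, so that $n(r_*)=1$. By (6), $b(Y)\lesssim h(r)$ if $Y$ lies within distance $r\ge r_*$ of $S^2$.

Let $X$ be the open $\varepsilon^{10}$-neighbourhood of $\{|u|\le9/10\}$. The *slice* is
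$$Z=X\cap\{||x|-1|<r_*\}.$$
A *piece* in an open set $U$ is a union of components of $X\cap U$. Outside the $\varepsilon^{10}/2$-neighbourhood of $\{|u|\le9/10\}$ we have $\mu\le\varepsilon^{100}$. Multiplying by a cutoff that equals $1$ on this neighbourhood and is supported in $X$, we get for every piece $Y$
$$\Big|\int_YS:\nabla V\Big|\le\varepsilon^{80}\int(|V|+|\nabla V|),\qquad V\in C^1_c(U;\mathbb R^3). \tag{8}$$
The right-hand side is always smaller than the other errors that we keep, and we usually omit it.

Let $x_1\in Y$ and $B_\rho(x_1)\subset U$, with $\rho\ge2\varepsilon^{10}$. Let $0\le g\le1$ equal $1$ on $B_{2\varepsilon^{10}}(x_1)$, with $|\nabla g|\lesssim\varepsilon^{-2}$. That small ball contains a ball of radius $\varepsilon^{10}$ which lies in $Y$ and is centred in $\{|u|\le9/10\}$. Hence the proof of (5), with the weight $g$, gives a constant $c_0>0$ such that
$$\frac1{\rho^2}\int_{Y\cap B_\rho(x_1)}g\mu\ \ge\ c_0-\int_{2\varepsilon^{10}}^\rho\frac1{t^2}\int_{Y\cap B_t(x_1)}|S\nabla g|\;dt. \tag{9}$$

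**The blow up of an axis.** Given $q\in S^2$, let $s$ be the distance from the line $\mathbb Rq$, $\theta$ the longitude about it, and $\varphi$ the angle from $q$. The coordinates $z=(x\cdot q,s)$ and $\theta$ realize the real blow up of this line. Note that $|z|=|x|$. The half-planes $\{\theta=\text{const}\}$ are called *pages*.

Write $v=v'+v_\theta e_\theta$, where $v'=(v_1,v_2)$ is tangent to the page, and put
$$a=a_q=S(e_\theta,e_\theta)=|v'|^2+\xi .$$
Up to the factor $s^2$, this is the energy density of the angular variable $\theta$. For a function $\psi$, and for a field $f=(f_1,f_2)(z)$ tangent to the pages, direct computation gives
$$S:\nabla(\psi\,q\times x)=a\,\partial_\theta\psi-s\,v_\theta\,v'\cdot\nabla_z\psi, \tag{10}$$
$$S:\nabla f=\mu\operatorname{div}_zf-v'\otimes v':\nabla_zf+af_2/s. \tag{11}$$

Let $D$ be a disc in the $z$-plane of radius $r$, and let $s_0$ be the value of $s$ at its centre. We always require $\varepsilon^2\le r\le s_0/2$. The concentric disc of radius $\lambda r$ is $\lambda D$. Here $\lambda<1$ is arbitrary, and constants may depend on it.

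A piece *over* $D$ is a piece in $z^{-1}(D)$, and $Y|D=Y\cap z^{-1}(D)$. When $Y$ is understood, we write $\mu(D)$, $a(D)$, $\beta(D)$, $b(D)$ for the values on $Y|D$, and
$$E(D)=r^{-2}a(D),\qquad F(D)=r^{-2}\int_{Y|D}s^2a .$$
Suppose that $\mu(D)\lesssim r^2$ and that $Y|D$ lies within distance $H$ of the page $\theta_0$. Taking $\psi=\zeta(z)^2(\theta-\theta_0)$ in (10) yields the Caccioppoli inequality
$$a(\lambda D)\lesssim H^2+\varepsilon^4. \tag{12}$$

**Lemma 2.1.** *Let $Y$ be a piece over $D$ with $E(D)$ small. Let $m$ and $\alpha$ be the densities of the push-forwards of $\mu$ and $a$ from $Y$ to $D$. There is an integer $Q\ge0$, the multiplicity of $Y$, such that*
$$\int_{\lambda D}\Big|m-\frac\alpha2-Q\Big|\lesssim\int_Y\Big(\xi+\frac{a^2}\mu\Big)+\varepsilon^{50}r^2, \tag{13}$$
*with a constant that may depend on $Q$. If $Q=0$, then $Y|\lambda D$ is empty.*

***proof of Lemma 2.1.*** Let $y$ be arclength on the circle over $z$, and let $I(z)$ be the integral of $\xi+a^2/\mu$ on its intersection with $Y$. We first find an integer $N(z)$ with
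$$|m-\alpha/2-N|\lesssim I+\varepsilon^{50}. \tag{14}$$
Put $P=\kappa\partial_yu/\sqrt{2W(u)}$ and $\Phi(u)=\sigma^{-1}\int_0^u\sqrt{2W}$. Then $|\partial_yP|\lesssim1/\kappa$, and $a\ge\mu/2$ where $|P|\le\frac12$. Moreover
$$|\partial_y\Phi(u)|=\sqrt{(\mu+\xi)(\mu-a)}=\mu-a/2+O(\xi+a^2/\mu).$$
If $u$ has a zero in $Y$ on this circle with $|P|\le\frac14$, then $I(z)\gtrsim1$ and (14) is trivial. Otherwise let $N$ be the number of zeros. Let $g$ be smooth and odd, with $g(P)=\operatorname{sign}P$ for $|P|\ge\frac14$. Let $\chi$ be the cutoff used for (8), and let $\Psi=\Phi(u)-\frac12\operatorname{sign}u$. Then
$$\int\chi g(P)\,\partial_y\Phi(u)=N-\int\Psi\,\partial_y(\chi g(P)).$$
Since $|\Psi|\lesssim W(u)\lesssim\kappa\mu$, (14) follows.

Let $\tilde\alpha=\alpha+\varepsilon^{50}$. For $D_\rho(z)\subset D$, let $m_\rho(z)$ be the average of $m$ against a fixed bump, scaled so that it is positive exactly on $D_{\rho/2}(z)$. By (8) and (11), $\nabla m=\operatorname{div}A+B$ with $|A|+s|B|\lesssim\tilde\alpha$.

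Restrict $A$ and $B$ to $D_\rho(z)$. There $m$ is the sum of $\Delta^{-1}\operatorname{div}(\operatorname{div}A+B)$ and a harmonic function, whose gradient on $D_{\rho/2}(z)$ is $\lesssim\rho^{-3}\tilde\alpha(D_\rho(z))$. By the Calderón–Zygmund weak $(1,1)$ estimate and Chebyshev's inequality, $|m-m_\rho(z)|+\tilde\alpha\lesssim\rho^{-2}\tilde\alpha(D_\rho(z))$ on half of $D_{\rho/2}(z)$. With (14) this gives
$$\operatorname{dist}(m_\rho(z),\mathbb Z)\lesssim\rho^{-2}\tilde\alpha(D_\rho(z)). \tag{15}$$

Let $\rho_0=(1-\lambda)r$. By (15) and continuity, $m_{\rho_0}$ is close to a single integer $Q$ on $\lambda D$. Fix a small $c_1$. Let $\rho(z)$ be the supremum of the $\rho\le\rho_0$ with $\tilde\alpha(D_\rho(z))\ge c_1\rho^2$, or $0$ if there are none. Then $\rho(z)\le\rho_0/20$, and $|m_\rho(z)-Q|\le\frac18$ for $\rho>\rho(z)$. Hence $N=Q$ almost everywhere on $\{\rho(z)=0\}$.

If $\rho=\rho(z)>0$, then $m(D_{5\rho}(z))\lesssim\rho^2$. The Cauchy–Schwarz inequality gives $\int_{Y|D_\rho(z)}a^2/\mu\gtrsim\rho^2$. By Vitali's lemma, the integral of $1+m$ over $\{\rho(z)>0\}$ is $\lesssim\int_Ya^2/\mu$. This proves (13). The last assertion follows from (13), with a larger $\lambda$, and (9) with $g=1$. $\square$

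*Remark* 2.1. All the pieces that we meet have multiplicity bounded in terms of $\Lambda$, and we assume this tacitly. The multiplicity is additive, and it is constant along a continuous family of discs on which $E$ is small.

We call $Y$ *tight* over the union of such a family if one component has the whole multiplicity. That component then contains everything over the discs $\lambda D$. If $Y$ is not tight, all its components have smaller multiplicity, and at most $Q$ of them meet the part over the discs $\lambda D$.

**A Poincaré inequality.** The next lemma has a logarithmic loss, but only in the error $b$ and not in the main term. This is what will keep the number of edges bounded.

**Lemma 2.2.** *Let $Y$ be a piece over $D$, $z\in\lambda D$ and $2\varepsilon^{10}\le\rho\le\rho_0=(1-\lambda)r/4$. Then*
$$a(D_\rho(z))\lesssim(\rho/r)^{1/2}a(D)+\sup_{\rho\le t\le\rho_0}(\rho/t)^{1/2}\big(\beta(D_t(z))+\varepsilon^{10}\big), \tag{16}$$
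$$s_0\,\big|\theta(Y|D_\rho(z))\big|\lesssim\frac{\mu(D_{2\rho}(z))}{\rho^2}\Big((\rho/r)^{1/4}a(D)^{1/2}+b(D)\Big), \tag{17}$$
*where $|\theta(\cdot)|$ denotes the measure of the set of longitudes. In particular, if $E(D)$ is small,*
$$s_0\,|\theta(Y|\lambda D)|\lesssim rE(D)^{1/2}+b(D). \tag{18}$$

As in [4], we shall bound the oscillation of $\theta$ on a connected set by the measure of its image, summing (18) over a covering.

***proof of Lemma 2.2.*** Use orthonormal coordinates $(w_1,w_2)$ centred at $z$, with the first axis in the direction $e=z/|z|$. Over $D_\rho(z)$ we have $|v'\cdot e|\lesssim|v\cdot x|+\rho|v'|$.

For small $\tau$ choose $g\in C_c^\infty(-\frac12,\frac12)$ with $g'=1$ on $[-\tau,\tau]$ and $-C\tau\le g'\le1$. Let $\Psi=\rho^2g(w_1/\rho)g(w_2/\rho)$, and insert the divergence-free field $(\partial_{w_2}\Psi,-\partial_{w_1}\Psi)$ in (11). The coefficient of $(v'\cdot e^\perp)^2$ is $\partial_{w_1}\partial_{w_2}\Psi$. It equals $1$ on $D_{\tau\rho}(z)$ and is at least $-C\tau$ everywhere. Every other term contains a factor $v'\cdot e$ or is $O(a\rho/s_0)$.

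Fixing $\tau$, we obtain for small $\rho/r$
$$a(D_{\tau\rho}(z))\le\tau^{3/4}a(D_\rho(z))+C\big(\beta(D_\rho(z))+\varepsilon^{10}\big).$$
Iteration gives (16).

Let $d$ be $M$ times the last factor in (17), and let $x_1\in Y|D_\rho(z)$. We may assume $d<s_0$. Apply (9) with a cutoff $g(\theta)$ supported within $2d/s_0$ of $\theta(x_1)$. Then $|S\nabla g|\lesssim\sqrt{a\mu}/d$. By (16), the last term of (9) is at most
$$\frac Cd\int_{2\varepsilon^{10}}^\rho a\big(D_t(z(x_1))\big)^{1/2}\frac{dt}t\le\frac CM .$$
For large $M$, the arc of radius $2d/s_0$ about any longitude of $Y|D_\rho(z)$ therefore carries energy $\gtrsim\rho^2$ over $D_{2\rho}(z)$. Taking a maximal disjoint family of such arcs proves (17). A covering of $\lambda D$ and (13) give (18). $\square$

**Lemma 2.3.** *Let $Y_k$ be pieces over discs $D_k$ of radii $r_k$, for possibly different solutions. Suppose that $h_k\to0$, $E(D_k)=O(h_k^2)$ and $b(D_k)=o(h_kr_k)$. Then*
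$$\int_{Y_k|\lambda D_k}a^2/\mu=o(h_k^2r_k^2).$$

***proof of Lemma 2.3.*** We use induction on the multiplicity $Q$, pass freely to subsequences, and drop the index $k$. By (18) we may shrink the disc, pass to a component, and assume that $y=s_0(\theta-\theta_0)/(hr)$ is bounded.

Rescale $D$ to the unit disc. The sets $(z,y)(Y)$ converge in the Hausdorff sense to a closed set $\mathcal K$. The push-forwards of $a^2/(\mu h^2r^2)$ converge to a measure $\omega$ on $\mathcal K$. We must show that $\omega=0$ over the open disc.

Suppose that the fibre of $\mathcal K$ over $z$ has at least two points. By (17), over a small disc about $z$ the function $y$ omits a value between them. There $Y$ splits into two pieces of positive multiplicity, so $\omega$ vanishes near that fibre by induction.

Next add to (10), with $\psi=\psi(z)$, the identity for the field $-(\theta-\theta_0)s^2\nabla\psi$. The terms containing $v_\theta v'$ cancel. It follows that the weak limit $\bar y$ of the densities of $Q^{-1}z_*(y\mu)$ solves $\operatorname{div}(\bar s^2\nabla\bar y)=0$, where $\bar s=\lim s/s_0$. So $\bar y$ is smooth. By (13), a fibre of $\mathcal K$ consisting of one point is $\{\bar y(z)\}$. Hence $\omega$ is carried by the graph of $\bar y$.

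Let $N=hr(s/s_0)^2\nabla(y-\bar y)=(s/s_0)e_\theta+O(h)$. Test with $\zeta(z)g(y-\bar y)N$, where $\zeta\ge0$ is a cutoff, $g'\ge0$, $g'=1$ on $[-\delta,\delta]$ and $|g|\le2\delta$. By (10), $|S:\nabla(\zeta N)|\le C(\sqrt{a\mu}+h\mu)/r$. Therefore
$$\int_Y\zeta\,g'(y-\bar y)\,S(N,N)\le C\delta h^2r^2,$$
with $C$ independent of $\delta$ and $k$. Since $a^2/\mu\le C(S(N,N)+h^2a)$, we get $\int\zeta\,d\omega\le C\delta$. Let $\delta\to0$. $\square$

## 3 Proof of the rate of decay.

We first cover the slice by boundedly many parts that are straight up to the error $h$ (Lemma 3.7). We then replace these parts by the edges of a net (Lemma 3.8).

**Filling the hole.** Let $Y$ be a piece in $B_{r_2}(x_0)$, and blow up the axis through $x_0$. For balls centred at $x_0$, put
$$\mathcal D(\rho',\rho)=\int_{Y\cap B_\rho\setminus B_{\rho'}}\frac{\xi+(v\cdot\nu)^2}{|x-x_0|^2}.$$

**Lemma 3.1.** *There is $\gamma_1>0$ with the following property. Let $\delta$ be small and $L\ge100$. Suppose that $\mathcal D(\rho,2\rho)\le\delta^2$ for $r_1\le\rho\le r_2/2$, and $b(Y\cap B_\rho)\le\delta\rho(r_1/\rho)^{3/4}$ for $r_1\le\rho\le r_2$. Then $\theta$ oscillates by at most $C\delta L^{-\gamma_1}$ on each component of*
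$$Y\cap\{Lr_1<|x-x_0|<r_2/L,\ \ s>\tfrac12|x-x_0|\}.$$
*Boundedly many components meet the smaller sector $\{2Lr_1<|x-x_0|<r_2/2L,\ s>\frac34|x-x_0|\}$, and each of them meets every dyadic annulus of it.*

***proof of Lemma 3.1.*** Fix $0\le\omega\in C_c^\infty(\frac12,1)$ with $\pi\int\omega(t)\,dt/t=1$. Let
$$w=\frac{\omega(|x-x_0|/\rho)}{|x-x_0|^2},\qquad G(\rho)=\int_Yw\,S(\nu,\nu).$$
The integral of $w$ over a page is $1$. Testing with radial multiples of $(x-x_0)/|x-x_0|^2$ gives
$$\mathcal D(\rho',\rho/2)\lesssim G(\rho)-G(\rho')\lesssim\mathcal D(\rho'/2,\rho). \tag{19}$$
We claim that
$$\operatorname{dist}(G(\rho),\mathbb Z)\lesssim\mathcal D(\rho/8,8\rho)+\rho^{-2}b(Y\cap B_{8\rho})^2. \tag{20}$$
We may assume that the right-hand side is small. Where $|x-x_0|\approx\rho$, the identity $v\cdot x_0=v\cdot x-v\cdot(x-x_0)$ gives
$$\xi+v_1^2+(s/\rho)^2v_2^2\lesssim\beta+(v\cdot\nu)^2. \tag{21}$$
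Thus, away from the axis, the defect of monotonicity controls the angular energy $a$.

Take $k\in C_c^\infty(\frac12,1)$ with integral $1$, and let $w_1=\rho^{-1}k(s/\rho)\int_0^\infty w\,ds$. Use (11) with $f=(0,\int_0^s(w-w_1))$. This field is smooth across the axis and vanishes on $B_{\rho/2}$. It satisfies
$$|f_2/s|\lesssim\rho^{-2},\qquad|\partial_1f_2|\lesssim s\rho^{-3},\qquad|\partial_2f_2-f_2/s|\lesssim s^2\rho^{-4}.$$
By (21), $G(\rho)=\int_Yw_1\mu$ up to the error allowed in (20). On the support of $w_1$ we have $s\approx\rho$, so Lemma 2.1 proves (20).

By (20) and continuity, $G$ stays within $C\delta^2$ of one integer on $[8r_1,r_2/8]$. Let $T(L)=\mathcal D(Lr_1,r_2/L)$. Then $T(16)\lesssim\delta^2$ by (19). Applying (20) at $Lr_1$ and at $r_2/L$ gives
$$T(8L)\le C\big(T(L/8)-T(8L)\big)+C\delta^2L^{-3/2}.$$
Add $CT(8L)$ to both sides and iterate. We obtain $T(L)\lesssim\delta^2L^{-2\gamma_1}$ for some $\gamma_1\in(0,\frac12)$.

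By (21) and (18), the longitudes attained in the sector at distance $\approx\rho$ from $x_0$ have measure $\lesssim\delta(r_1/\rho+\rho/r_2)^{\gamma_1}$. Summing over dyadic $\rho$ bounds the oscillation. The last assertion follows from Remark 2.1. $\square$

**Conservation of the angular energy.** In three steps we show that $F$ hardly changes from one disc to the next.

**Lemma 3.2.** *Given $\lambda$ and $\delta>0$ there are $\eta$ and $M$ with the following property. If $r\le\eta$ and $E(D)\le\eta^2$, then any discs $D',D''\subset\lambda D$ of radii at least $\delta r$ satisfy*
$$|F(D')-F(D'')|\le\delta F(D)+Ms_0^2\,b(D)^2/r^2 .$$

***proof of Lemma 3.2.*** Otherwise there are counterexamples with $r\to0$, $E(D)\to0$ and $b(D)^2=o(a(D))$. Rescale $D$ to the unit disc, with coordinates $(x_1,x_2)$, and let $\bar\alpha$ be a weak limit of $\alpha/E(D)$. By Lemmas 2.1 and 2.3, $(m-Q)/E(D)\to\bar\alpha/2$.

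Let $e$ be the limiting direction of the centres, $\tau=e^\perp$, and $k=\lim r/s_0$. Since $\int(v'\cdot e)^2=o(a(D))$, (11) gives
$$\int\Big(\tfrac12\operatorname{div}f-\tau\cdot\partial_\tau f+\frac{kf_2}{1+kx_2}\Big)d\bar\alpha=0$$
for all test fields $f$. If $k=0$, this says that $\bar\alpha$ is constant. If $k>0$, then $s_0\to0$, so $\tau=(0,\pm1)$, and it says that $(1+kx_2)^2\bar\alpha$ is constant. In both cases $F(D')-F(D'')=o(F(D))$, a contradiction. $\square$

**Lemma 3.3.** *For every $\eta_1>0$ there is $\eta>0$ with the following property. Let $Y$ be a piece over $D_r$, with $r\le\eta$ and $E(D_r)\le\eta^2$. Suppose that the concentric discs satisfy $b(D_\rho)\le\eta\rho(r_1/\rho)^{3/4}$ for $r_1\le\rho\le r$. Then $E(D_\rho)\le\eta_1^2$ for these $\rho$.*

***proof of Lemma 3.3.*** We use induction on $Q$, the case $Q=0$ being clear. Take $\eta\ll\eta_2\ll\eta_1$, where $\eta_2$ is below the threshold that gives the conclusion, with $\eta_1/Q$, for smaller multiplicities.

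We may assume that there is a largest $\rho_1\in[r_1,r]$ with $E(D_{\rho_1})=\eta_2^2$. Note that $\rho_1\le\eta r/\eta_2$. If $Y$ is not tight over $D_{\rho_1}$, we apply the inductive hypothesis to its components and are done. We show that it cannot be tight.

If it were, choose $x_0\in Y|D_{\rho_1/2}$ and let $\Pi$ be the plane of its page. By Remark 2.1, for $\rho_1\le\rho\le r/4$ the set $Y|D_\rho$ lies in the component of $Y|D_{2\rho}$ containing $x_0$. By (18),
$$\operatorname{dist}(\cdot,\Pi)\lesssim\rho\big(E(D_{4\rho})^{1/2}+\eta\big)\quad\text{on }Y|D_\rho. \tag{22}$$
So $(v\cdot\nu)^2\lesssim a+\eta_2^2\mu$ at distances between $4\rho_1$ and $r/16$ from $x_0$. Lemma 3.1 applies in this range, with $C\eta_2$ in place of $\delta$.

At distance $\approx r/L$ from $x_0$ we have $E\lesssim L^2\eta^2$. By (22), the longitudes about $x_0$ in the sector are there within $CL\eta$ of those of $\Pi$. By Lemma 3.1, they are within $C(L^{-\gamma_1}\eta_2+L\eta)$ of those of $\Pi$ in the whole smaller sector.

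Let $\rho_2=20L\rho_1$. Let $D'$ have radius $\rho_2/100$ and centre on $\{|z|=|x_0|\}$, at distance $\rho_2$ from $z(x_0)$. Then $Y|D'$ lies in the smaller sector, and (12) gives $E(\frac12D')\lesssim L^{-2\gamma_1}\eta_2^2+L^2\eta^2$. Lemma 3.2 on $D_{2\rho_2}$ now gives
$$\eta_2^2=E(D_{\rho_1})\lesssim(L^{-2\gamma_1}+\delta)\eta_2^2+(L^2+M)\eta^2 .$$
This is false if we choose $L$ large and then $\delta$, $\eta_2$ and $\eta$ small, in this order. $\square$

**Lemma 3.4.** *Lemma 3.2 holds, for other $\eta$ and $M$, with the conclusion*
$$F(D')\le(1+\delta)F(D'')+Ms_0^2\,b(D)^2/r^2 .$$

***proof of Lemma 3.4.*** Let $b=b(D)$ and $\lambda<\lambda'<\lambda''<1$. Let $\rho_k=2^{-k}\rho_0$, where $\rho_0$ is a small multiple of $\delta r$. Given $\eta_1$, Lemma 3.3 provides $\eta'$ such that, for small $\eta$, $E\le\eta_1^2$ on all discs centred in $\lambda''D$ with radii in $[b/\eta',4\rho_0]$. If $\rho_0\le2b/\eta'$, the conclusion holds with $M$ large. Otherwise let $k_0$ be the first index with $\rho_{k_0}\le2b/\eta'$.

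Put $g(z,\rho)=a(D_\rho(z))+M'b^2$, with $M'$ large. We claim that, for an absolute constant $N$,
$$g(z,4\rho_k)\le Ng(z,\rho_k)$$
whenever $k\le k_0$ and $z$ is within $\lambda''r-8\rho_k$ of the centre of $D$.

For $k=k_0$ this follows from the choice of $M'$. Assume it for $k+1$. If $\eta_1$ is small, Lemma 3.2 with $1/N$ in place of $\delta$ gives $g(z,2\rho_{k+1})\le C_0g(z,\rho_{k+1})$, where $C_0$ does not depend on $N$. So moving $z$ by $\rho_{k+1}$ increases $g(z,\rho_{k+1})$ by at most the factor $C_0$. A disc of radius $4\rho_k$ is covered by an absolute number $N_0$ of discs of radius $\rho_{k+1}$. The claim for $k$ follows, with $N=N_0C_0^8$.

The case $k=0$ gives $a(\lambda'D)\le C(\lambda,\delta)(a(D'')+M'b^2)$. Insert this in Lemma 3.2, applied on $\lambda'D$ with a much smaller $\delta$. $\square$

**Decomposition of the slice.** Let $D_\rho(\varphi)$ be the disc of radius $\rho$ centred at the point of $\{|z|=1\}$ with polar angle $\varphi$. Fix $c\in(0,\frac14]$ and a point $p\in S^2$ with coordinates $(\varphi_0,\theta_0)$. Put $D(t)=D_{ct}(\varphi_0+t)$.

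A *$(c,\eta)$-horn* over $[r_1,r_2]$ with tip $p$ is a piece $Y$ of positive multiplicity over $\bigcup_{r_1\le t\le r_2}D(t)$ such that

- $r_2\le\eta$, $n(r_1)\le\eta$, and $|\varphi-\frac\pi2|<\frac1{10}$ on $Y$;
- $E(D(t))\le\eta^2$ and $|\theta-\theta_0|\le\eta t$ on $Y|D(t)$, for every $t$.

We always take $\eta$ small in terms of $c$. The *core* of the horn is $Y\cap Z\cap\{r_1\le\varphi-\varphi_0\le r_2\}$. The horn is *tight on* an interval if it is tight over the union of the corresponding discs $\frac12D(t)$.

We shall blow up other axes $q'$ as well. Let $\Pi$ be the plane of the page $\theta_0$. Call $q'$ *far* if $|q'\cdot p|\le\frac35$ and $\operatorname{dist}(q',\Pi)\lesssim\eta$. Call it *near at scale $t$* if $|q'-p|\lesssim\eta t$; in this case we only consider the discs $D(t')$ with $t'\ge t$.

In either case, on $Y|D(t')$ the new polar angle is $\pm\varphi+\text{const}+O(\eta t')$, and $Y|D(t')$ lies within $C\eta t'$ of a page of $q'$. So $Y$ restricts to a piece over slightly smaller discs in the new coordinates. It has the same multiplicity, and $E_{q'}\lesssim\eta^2$ by (12). We use the same names for corresponding discs.

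Iterate Lemma 3.4 along the horn, with $\delta$ small in terms of $c$. This gives
$$E_{q'}(\tfrac34D(t'))\lesssim(t/t')^{1/4}E_{q'}(\tfrac1{10}D(t))+n(t')^2\qquad(q'\text{ far},\ t'\le t), \tag{23}$$
$$F_{q'}(\tfrac34D(t'))\lesssim(t'/t)^{1/4}F_{q'}(\tfrac1{10}D(t))+h(t')^2\qquad(q'\text{ near},\ t'\ge t). \tag{24}$$

Define the *tilt* $\tau(t)$ by
$$\tau(t)^2=\min_{q'}\ t^{-2}a_{q'}\big(Y|\tfrac12D(t)\big),$$
where the minimum is over the $q'\in S^2$ with $|q'\cdot x|\le\frac12$ on that set. We have $\tau(t)\lesssim\eta$. A minimizer is far: at some point both $a_q$ and $a_{q'}$ are $\lesssim\eta^2\mu$, so the two pages through that point make an angle $O(\eta)$.

**Lemma 3.5.** *Given $c$, there are $L$, $M_0$ and $\eta$ with the following property. If a $(c,\eta)$-horn is tight on $[r_1,t]$, $\tau(t)\ge M_0n(t)$ and $Lt\le r_2$, then it is not tight on $[Lt,r_2]$.*

***proof of Lemma 3.5.*** Write $\tau=\tau(t)$ and let $q'$ be a minimizer. Sum (18) over the scales $t'\le t$, using (23). By tightness, $Y|\frac14D(t)$ lies within $C\tau t$ of a page of $q'$. This page contains a point $p'\in S^2$ with $|p'-p|\lesssim\eta t$.

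Blow up the axis through $p'$. By (12), $F_{p'}(\frac1{10}D(t))\lesssim\tau^2t^2$. Since $s\approx t'$ at scale $t'$, (24) gives
$$E_{p'}(\tfrac34D(t'))\lesssim\tau^2(t/t')^{3/2}\qquad(t'\ge t).$$
By (18), the longitudes about $p'$ attained over $\bigcup_{t'\ge Lt}\frac12D(t')$ have measure $\lesssim\tau L^{-3/4}$.

Suppose that the horn is tight on $[Lt,r_2]$. Then $Y|\frac14D(Lt)$ lies within $C\tau L^{-3/4}\cdot Lt$ of a page of $p'$. Let $q''$ be the unit vector in this page orthogonal to $p'$. It is far, and $E_{q''}(\frac1{10}D(Lt))\lesssim\tau^2L^{-3/2}$ by (12). Returning to scale $t$ by (23), we get
$$\tau^2\lesssim L^{-5/4}\tau^2+M_0^{-2}\tau^2,$$
which is false for large $L$ and $M_0$. $\square$

A *thin set* is the part of $Y\cap Z$ over $\bigcup_{r_1\le t'\le t}\frac14D(t')$, where $Y$ is a horn with $\tau(t)\le Mn(t)$. Only finitely many values of $c$ and $M$, depending on $\Lambda$, will occur.

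**Lemma 3.6.** *Given $c$, if $\eta$ is small then the core of every $(c,\eta)$-horn is covered by boundedly many thin sets.*

***proof of Lemma 3.6.*** We use induction on the multiplicity $Q$, for all $c$ at once. If a horn is not tight on an interval, the corresponding part of its core is covered by the cores of at most $Q$ $(c/2,2\eta)$-horns of smaller multiplicity. The inductive hypothesis then applies.

*The case $r_2\le2r_1$.* Divide the range of $\varphi$ into boundedly many intervals of length at most $\rho_0=cr_1/1000$, and fix one of them, $J$. Choose $\eta_1$ small enough for the uses of Lemma 3.5 and of the inductive hypothesis below. By Lemma 3.3, $E\le\eta_1^2$ on $D_\rho(\varphi)$ for $\varphi\in J$ and $\rho_*\le\rho\le500\rho_0$. Here $\rho_*$ is defined by setting $n(\rho_*)$ equal to a small constant depending on $\eta_1$.

Consider the discs $D'=D_\rho(\varphi)$ with $\varphi\in J$ and $\rho=2^{-k}\rho_0\ge\rho_*$. There are two possibilities.

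(a) $Y$ is not tight over $\frac12D'$. By (18), its components restrict to $(\frac18,C\eta_1)$-horns of smaller multiplicity over $[3\rho/4,5\rho/4]$. Their cores cover $Y\cap Z$ over $\frac14D'$.

(b) $Y$ is tight over $\frac12D'$. Then (22) holds on the larger concentric discs. So in each of the two directions (replace $q$ by $-q$), $Y$ restricts to a $(\frac14,C\eta_1)$-horn over $[4\rho,10\rho_0]$ whose first disc is $D'$. Call $D'$ *essential* if the tilt on this disc is at least $Mn(4\rho)$. Otherwise the part of $Y\cap Z$ over $\frac14D'$ is thin.

Thus the conclusion holds over $\frac14D'$ whenever $D'$ is not essential. Choose $M\ge M_0$ so large that no disc of the smallest radius is essential.

If there is no essential disc, use the discs of radius $\rho_0$. Otherwise take an essential disc of least radius $\rho$. The part of $J$ within $4L\rho$ of its centre is handled by boundedly many discs of radius $\rho/2$, none of them essential. The rest lies in the cores of the two horns in (b), in ranges where they are not tight by Lemma 3.5.

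*The general case.* Among the numbers $t=2^jr_1\le r_2$, take the first for which the horn is tight on $[r_1,t]$ and $\tau(t)\ge M_0n(t)$. If there is none, take the last. On $[r_1,t/2]$ the horn is either not tight or has thin core. On $[t/2,Lt]$ we apply the first case boundedly many times. On $[Lt,r_2]$ it is not tight, by Lemma 3.5. $\square$

**Lemma 3.7.** *The slice $Z$ is covered by boundedly many thin sets and balls of radius $\lesssim r_*$.*

***proof of Lemma 3.7.*** Let $G(p,\rho)$ be the function in the proof of Lemma 3.1, with centre $p\in S^2$ and with the integral over all of $\mathbb R^3$. It is nonnegative, bounded, and nondecreasing in $\rho$. Fix a small $\delta$ and define $\rho_*$ by $n(\rho_*)=\delta$.

We prove the following by induction on $j\ge-1$. If $\rho_*\le r\le\delta$, $A\subset S^2$ has diameter at most $r$, and $G(\cdot,r)\le j\delta^2$ on $A$, then $\{x\in Z:\hat x\in A\}$ has a covering as in the statement. For $j=-1$ the set $A$ is empty, and a bounded value of $j$ gives the lemma.

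After subdividing, assume that $\operatorname{diam}A\le10^{-4}r$. Let $\rho_1$ be the infimum of the $\rho\in[\rho_*,r]$ with $\sup_AG(\cdot,\rho)>(j-1)\delta^2$. If there are none, we are done by induction. Otherwise pick $p\in A$ with $G(p,\min(2\rho_1,r))>(j-1)\delta^2$.

By (19), Lemma 3.1 applies to $X$ about $p$, between the radii $2\rho_1$ and $r/2$. Each relevant component stays within angle $C\delta$ of a page of $p$. Take an axis orthogonal to $p$ in the plane of that page. By (12), the component restricts to a $(\frac18,C\delta)$-horn. So Lemma 3.6 covers the points at distance more than $C\rho_1$ from $p$.

If $\rho_1\le2\rho_*$, what remains lies in a ball of radius $\lesssim r_*$. Otherwise divide the remaining part of $A$ into boundedly many sets of diameter at most $\rho_1/2$. On them $G(\cdot,\rho_1/2)\le(j-1)\delta^2$, and the inductive hypothesis applies. $\square$

**Replacing the slice by a net.** Let $p_1,\dots,p_N\in S^2$, and let $m_{ij}=m_{ji}$ be integers in $[0,N]$. We require the spherical distance $d(p_i,p_j)$ to be at most $1$ when $m_{ij}>0$. Let $\nu_{ij}=p_i\times p_j/|p_i\times p_j|$. For a proper nonempty set $A$ of indices, let $\operatorname{sep}A=\min_{i\in A,\,j\notin A}|p_i-p_j|$. Define the length and the imbalance
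$$\mathcal L=\sum_{i<j}m_{ij}\,d(p_i,p_j),\qquad\mathcal G=\max_A\ (\operatorname{sep}A)^{3/4}\Big|\sum_{i\in A,\,j\notin A}m_{ij}\nu_{ij}\Big| .$$
Terms with $\operatorname{sep}A=0$ are taken to be zero.

**Lemma 3.8.** *There is such a configuration, with $N$ bounded, for which*
$$|2\pi\Theta(R)-\mathcal L|\lesssim r_*,\qquad\mathcal G\lesssim\varepsilon|\log\varepsilon| .$$

***proof of Lemma 3.8.*** For $g=g(\log|x|)$ and $\psi=\psi(\hat x)$ we shall use the identity
$$|x|^2\,S:\nabla\Big(g\psi\frac x{|x|^2}\Big)=g'\psi\,S(\hat x,\hat x)+g\psi\big(\xi+2(v\cdot\hat x)^2\big)-g\,(v\cdot x)(v\cdot\nabla\psi). \tag{25}$$

*Step 1: strands and edges.* Let $\bar r$ be a large multiple of $r_*$. A *strand* consists of an axis, a closed interval $I\subset(\frac\pi4,\frac{3\pi}4)$ with $\bar r\le|I|\le\frac12$, and a piece $Y$ over the union of the discs $D_{w(\varphi)}(\varphi)$, $\varphi\in I$. Here $w(\varphi)=c'\operatorname{dist}(\varphi,\partial I)+\bar r$ with $c'$ a small constant, and we require
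$$E(D_\rho(\varphi))\lesssim n(\rho)^2\qquad(\bar r\le\rho\le w(\varphi)).$$
The constant is independent of $\bar r/r_*$, so these values of $E$ are small. The *core* of the strand is $Y\cap Z\cap\{\varphi\in I\}$.

By (23), (16) and (6), a thin set is contained in the union of a ball of radius $\lesssim\bar r$ and the core of a strand, whose axis is the minimizer of the tilt. So $Z$ is covered by boundedly many such balls and cores.

For an interval $J\subset I$ and $t\ge\bar r$ with $|J|\lesssim t$, let $Y(J,t)$ be the part of $Y$ over the discs centred in $J$ of radii $\frac12\min(w(\varphi),t)$. It is covered by boundedly many discs of each dyadic size at most $t$. Hence (18) gives
$$|\theta(Y(J,t))|\lesssim h(t). \tag{26}$$

For each $\varphi\in\partial I$ and each component over $D_{\bar r/2}(\varphi)$, choose an *end point* on $S^2$ with polar angle $\varphi$ and a longitude attained on that component. Count it with the multiplicity of the component. Each component of $Y(I,|I|)$ has equally many initial and final end points. Match them, and call each matched pair $(p^-,p^+)$ an *edge*. By (26),
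$$d(p^-,p^+)=|I|+O(r_*),\qquad\frac{p^-\times p^+}{|p^-\times p^+|}=e_\theta(p^\pm)+O(n(|I|)). \tag{27}$$
Also by (26), every point $x$ of $Y$ over $D_{w(\varphi)/4}(\varphi)$ satisfies
$$\operatorname{dist}(x,\{\text{end points}\})\lesssim\operatorname{dist}(\varphi,\partial I)+\bar r. \tag{28}$$

*Step 2: making the strands disjoint.* We first observe that a point $x\in X$ with $r_*\le\delta:=||x|-1|\le\frac1{10}$ is joined to $S^2$ inside $X\cap B_{4\delta}(\hat x)$. Otherwise its component lies on one side of $S^2$. Apply (25) to this component, with bumps $g$ and $\psi$ at scale $\delta$. We can arrange that $g'$ has one sign on it and that $|g'|\psi\gtrsim1/\delta$ on $B_{\delta/2}(x)$. Then (9) and (6) give $\delta\lesssim\varepsilon^2+\varepsilon\delta^{1/2}$, which is false.

Enumerate the strands $Y_l$, with intervals $I_l$, polar angles $\varphi_l$ and cores $Z_l$. Let $P\subset S^2$ consist of their end points and the centres of the small balls, and put $d_P(x)=\operatorname{dist}(\hat x,P)$. By (28), there are $c_1$ and $C_1$ with the following property. If $x\in Z_l$ and $d_P(x)\ge C_1\bar r/2$, then the component of $X\cap B_{c_1d_P(x)}(x)$ containing $x$ lies in $Y_l\cap\{\varphi_l\in I_l\}$.

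Take $c_2\ll c_1$, enlarge $C_1$ so that $c_2C_1\bar r>r_*$, and let
$$\Omega=\{d_P>C_1\bar r,\ ||x|-1|<c_2d_P\}.$$
For $x\in X\cap\Omega$, the component of $X\cap B_{c_1d_P(x)/4}(\hat x)$ containing $x$ meets $Z$, by the observation. Label $x$ by the least $l$ such that this component meets $Z_l$. By the property of $c_1$, the label is locally constant, and the points with label $l$ form a piece $X_l\subset Y_l$ in $\Omega$.

Remove from $I_l$ the $C_2\bar r$-neighbourhoods of $\partial I_l$ and of $\varphi_l(P)$, and discard the remaining intervals shorter than $\bar r$. If $C_2$ is large and $c'$ is decreased, the preimages of the discs attached to each remaining interval lie in $\Omega$. So $X_l$ restricts to a strand over each such interval.

From now on we use only these new strands. They are disjoint. By (26), their cores cover $Z$ except for boundedly many balls of radius $\lesssim\bar r$. Let $P'=\{p_1,\dots,p_N\}$ consist of $P$, the centres of these balls, and the new end points. Let $m_{ij}$ be the number of edges joining $p_i$ and $p_j$; adding unused points, we may assume $m_{ij}\le N$. The observation and (28) give:

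$(*)$ If $x\in X$, $d_{P'}(x)\ge C_3\bar r$ and $||x|-1|\le c_3d_{P'}(x)$, then $x$ belongs to exactly one strand. For that strand $\varphi(x)\in I$ and $\operatorname{dist}(\varphi(x),\partial I)\gtrsim d_{P'}(x)$.

*Step 3: the length.* Let $\omega_w$ be a standard mollifier supported in $(-w,w)$, and put
$$\Gamma_w=\omega_w(\log|x|)\,S(\hat x,\hat x)\,|x|^{-2}dx .$$
By (7), $\Gamma_{r_*/2}$ has total mass $2\pi\Theta(R)+O(\varepsilon^2)$. A ball of radius $\lesssim\bar r$ contributes $O(r_*)$.

On a strand of multiplicity $Q$, take a partition of unity $\psi_j(\varphi)$ on $I$ minus end intervals of length $\bar r$. Choose it subordinate to intervals whose lengths $\rho_j$ are comparable to the radii of the discs. By (13), when $w$ is a small multiple of $\rho_j$,
$$\int_Y\psi_j\,d\Gamma_w=Q\int\psi_j\,d\varphi+O\big(h(\rho_j)^2/\rho_j\big).$$
Use (25) with $g'=\omega_w-\omega_{w/2}$. Since $|v\cdot\nabla\psi_j|\lesssim|v'|/\rho_j$, halving $w$ changes the left-hand side by
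$$O\big(\varepsilon^2w+\varepsilon w^{1/2}h(\rho_j)/\rho_j\big).$$
Summing over dyadic $w$, we find that the same formula holds for $w=r_*/2$. Finally $\sum_jh(\rho_j)^2/\rho_j\lesssim r_*$. So the core has mass $Q|I|+O(r_*)$, and (27) gives the first estimate.

*Step 4: the imbalance.* Let $r=\operatorname{sep}A$. We must show that
$$\Big|\sum_{i\in A,\,j\notin A}m_{ij}\nu_{ij}\Big|\lesssim n(r).$$
This is trivial if $r\lesssim\bar r$, so assume that $r/\bar r$ is large.

Take $\chi(\hat x)$ equal to $1$ within $r/4$ of $\{p_i\}_{i\in A}$ and to $0$ beyond distance $r/2$, with $|\nabla^k\chi|\lesssim r^{-k}$. Take a bump $\omega(|x|)$ about $1$, whose width is a small multiple of $r$, with $\int\omega(\rho)\rho\,d\rho=1$. For a unit vector $\zeta$, test $\operatorname{div}S=0$ with $\omega\chi\,\zeta\times x$. The term containing $\omega'$ is $O(\varepsilon r^{-1/2})$ by (6). Thus
$$\int\omega\,S(\nabla\chi,\zeta\times x)=O(n(r)). \tag{29}$$

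By $(*)$, this integral is a sum over the strands. On a strand we have $v\otimes v=\mu\,e_\theta\otimes e_\theta+O(\sqrt{a\mu})$, so its contribution is
$$\int_Y\omega\,\partial_\varphi\chi\;(\zeta\cdot e_\theta)\,\mu+O(n(r)).$$
Cover the values of $\varphi\in I$ attained on $\operatorname{spt}\chi$ by boundedly many disjoint intervals $J=[\varphi^-,\varphi^+]\subset I$ of length $\lesssim r$. Choose them so that $\chi=0$ on $\{\varphi=\varphi^\pm\}$ unless $\varphi^\pm\in\partial I$.

On a component of $Y(J,r)$ of multiplicity $Q'$, (26) allows us to replace $\theta$ by a constant $\theta'$, with error $O(n(r))$. By (28), $\partial_\varphi\chi(\varphi,\theta')$ vanishes when the distance of $\varphi$ from $\partial I$ is at most a small multiple of $r$. So (13) is needed only on discs of radius $\approx r$, and the component contributes
$$Q'\big(\chi(\varphi^+,\theta')-\chi(\varphi^-,\theta')\big)\,\zeta\cdot e_\theta(\theta')+O(n(r)).$$

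Since $\chi$ is constant within $r/4$ of each end point, (29) becomes
$$\sum_{\text{edges}}\big(\chi(p^+)e_\theta(p^+)-\chi(p^-)e_\theta(p^-)\big)=O(n(r)).$$
An edge with $\chi(p^+)=\chi(p^-)$ contributes $O(h(1))=O(n(r))$. Every other edge has $|I|\gtrsim r$, and (27) gives the conclusion. $\square$

***proof of Theorem 1.2.*** There are finitely many choices of $N$ and $(m_{ij})$ in Lemma 3.8. Lemma A.1 therefore gives a finite set $\Sigma'$ and $\gamma'\in(0,\frac13)$, depending only on $\Lambda$, such that
$$\operatorname{dist}(2\pi\Theta(R),\Sigma')\lesssim r_*+(\varepsilon|\log\varepsilon|)^{1+\gamma'}\lesssim\varepsilon^{1+\gamma'/2}.$$
This is (3). $\square$

***proof of Theorem 1.1.*** Let $R_k=16^k$, $\Theta_k=\Theta(R_k)$ and $\varepsilon_k^2=\Theta_{k+1}-\Theta_{k-1}+R_k^{-1/10}$. The function
$$H(y)=\int_0^y\operatorname{dist}(t,\Sigma)^{-1/(1+\gamma)}dt$$
is bounded on $[0,\Lambda]$. By (3), its derivative on $[\Theta_{k-1},\Theta_{k+1}]$ is $\gtrsim1/\varepsilon_k$. Hence
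$$\varepsilon_k\lesssim H(\Theta_{k+1})-H(\Theta_{k-1})+R_k^{-1/20}.$$
Summing over $k$ bounds the integral in (2) in terms of $\Lambda$.

Let $\psi\in C_c^1(\mathbb R^3\setminus\{0\})$. Test $\operatorname{div}S=0$ with $\psi x$, taking $\kappa=1/R$. By (5), for some $A$ depending on $\psi$,
$$\Big|R\frac d{dR}\int\psi\,d\mu_R\Big|=\Big|\int\psi\xi-(v\cdot x)(v\cdot\nabla\psi)\Big|\le C_\psi\big(\Theta(AR)-\Theta(R/A)\big)^{1/2}.$$
By (2), $\int\psi\,d\mu_R$ has a limit. Since $\mu_R(B_\rho)\lesssim\rho^2$, the measures $\mu_R$ converge.

Let $K\subset S^2\setminus\Gamma$ be compact and connected. By the lower density bound after (5), the original solution satisfies $|u|>9/10$ on $RK$ for all large $R$. Its sign on the union of these sets is constant, and exponential decay gives the uniform limit $\pm1$.

Finally, (3) shows that $\Theta(\infty)\in\Sigma$. So for large $k$ the decreasing sequence $f_k=\Theta(\infty)-\Theta_k+R_k^{-1/10}$ satisfies
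$$f_{k+1}^{2/(1+\gamma)}\lesssim f_{k-1}-f_{k+1}.$$
This nonlinear hole-filling inequality gives $f_k=O(k^{-(1+\gamma)/(1-\gamma)})$, which implies the stated rate. $\square$

## Appendix

We prove the finite-dimensional inequality used above. The classical Łojasiewicz inequality does not apply directly, because vertices may collide and $\mathcal G$ gives little weight to short edges.

We use three standard facts about bounded subanalytic sets [6]. Such a set has finitely many components, each connected by piecewise analytic arcs. Every point of its closure is the initial point of an analytic arc which otherwise lies in the set. A subanalytic function of one variable has a Puiseux expansion at each end of its domain.

**Lemma A.1.** *Fix $N$ and $(m_{ij})$. There are a finite set $\Sigma'$ and constants $C,\gamma'>0$ such that every configuration satisfies $\operatorname{dist}(\mathcal L,\Sigma')\le C\mathcal G^{1+\gamma'}$.*

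***proof of Lemma A.1.*** The configurations form a compact semialgebraic set, on which $\mathcal L$ and $\mathcal G$ are continuous and subanalytic. Let $p(t)$, $t\ge0$, be an analytic arc in it, and put $w_i=p_i\times\dot p_i$. For small $t>0$, omitting pairs that coincide identically,
$$\dot{\mathcal L}=\sum_{i<j}m_{ij}\,\nu_{ij}\cdot(w_j-w_i)=\sum_{k=1}^3\int_{\mathbb R}\ \sum_{i\in A_{k,y},\ j\notin A_{k,y}}m_{ij}\nu_{ij}^k\;dy,$$
where $A_{k,y}=\{i:w_i^k<y\}$.

By analyticity, $|\dot p_i-\dot p_j|\le C|p_i-p_j|/t$. Therefore
$$|w_i-w_j|\le C\min\big(1,|p_i-p_j|/t\big)\le C\big(|p_i-p_j|/t\big)^{3/4}.$$
So the set of $y$ for which $A_{k,y}$ equals a given $A$ has length at most $C(\operatorname{sep}A/t)^{3/4}$. It follows that $|\dot{\mathcal L}|\le Ct^{-3/4}\mathcal G$. Since $\mathcal G(p(t))$ is monotone for small $t$, an arc with $\mathcal G(p(0))=0$ satisfies
$$|\mathcal L(p(t))-\mathcal L(p(0))|\le Ct^{1/4}\,\mathcal G(p(t)). \tag{30}$$
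In particular $\mathcal L$ is constant on each component of $\{\mathcal G=0\}$. Let $\Sigma'$ be the finite set of its values there.

The function $\phi(\delta)=\max\{\operatorname{dist}(\mathcal L,\Sigma'):\mathcal G\le\delta\}$ is subanalytic. If the lemma were false, its Puiseux expansion would give $\phi(\delta)\ge c\delta$ for small $\delta$. The set $\{\mathcal G>0,\ \operatorname{dist}(\mathcal L,\Sigma')\ge c\,\mathcal G\}$ would then accumulate at a point of $\{\mathcal G=0\}$. An analytic arc entering the set from that point contradicts (30). $\square$
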